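\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\Res}{\mathcal R}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Finite Morse index solutions in the plane]{Finite Morse index solutions of bistable fractional equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35R11, 35J61; Secondary: 35B08, 35B35, 35B53.}
\keywords{Fractional Allen--Cahn equation, Morse index, one-dimensional symmetry, saddle solutions.}

\begin{abstract}
We find all the powers $s\in(0,1)$ for which every finite Morse index solution of $(-\Delta)^su=f(u)$ in $\re^2$ is one-dimensional, where $f$ is odd and bistable. This property holds if and only if $s<s_*$. The constant $s_*=0.458\ldots$ is the root of an explicit equation and does not depend on $f$.

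More precisely, for each $s<1/2$ we determine the possible numbers of ends of a solution with finite Morse index. The largest one is asymptotic to $(1-2s)^{-1/2}$ as $s\uparrow1/2$. For $s_*<s<1/2$ we also construct a continuum of solutions with finite Morse index, all asymptotic to the same orthogonal cross. This last result does not need $f$ to be odd.
\end{abstract}

\maketitle

\section{Introduction and results}

We study entire solutions with finite Morse index of
\begin{equation}\label{eq}
\Ds u=f(u),\qquad |u|\le1\qquad\text{in }\re^2,
\end{equation}
where $0<s<1$ and $f$ is a bistable nonlinearity such as $u-u^3$ or $\sin(\pi u)$. The question is whether such a solution must be one-dimensional, that is, a function of $x\cdot e$ for some direction $e$. This is the finite Morse index version of a conjecture of De Giorgi.

For the Allen--Cahn equation $-\Delta u=u-u^3$ in the plane, monotone solutions are one-dimensional by a theorem of Ghoussoub and Gui \cite{GG}, but solutions with finite Morse index need not be. Dang, Fife, and Peletier \cite{DFP} found a saddle solution vanishing on two orthogonal lines. Solutions with any even number of ends were constructed in \cite{ACM,dPKPW}. Kowalczyk, Liu, and Pacard \cite{KLP} showed that solutions with finitely many ends have finite Morse index, and Wang and Wei \cite{WW} proved the converse.

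For the fractional equation, stable solutions in the plane are one-dimensional for every $s$; see \cite{CSM,CSi,SV}. When $s<1/2$, solutions are governed at large scales by the nonlocal minimal surfaces of Caffarelli, Roquejoffre, and Savin \cite{CRS}, and they are more rigid than in the classical case. In dimensions $n\ge3$, Cabr\'e, Cinti, and Serra \cite{CCS} reduced the symmetry of stable solutions to the flatness of stable nonlocal minimal cones. Caselli, Florit-Simon, and Serra \cite{CFS} extended this reduction to solutions with finite Morse index. The flatness of such cones in $\re^3$ has recently been obtained in \cite{R3}. Energy estimates for solutions with finite Morse index are proved in \cite{Gui}.

The plane is not covered by the reduction in \cite{CFS}. As noted in \cite{CCS}, the cross $\{x_1x_2>0\}$ is stable away from its vertex when $s$ is close to $1/2$. On the other hand, Caselli \cite{Ca} proved that for $s$ close to $0$ the only planar nonlocal minimal cones which are stable away from the vertex are half-planes. Thus the answer for \eqref{eq} should depend on $s$. In this paper we give it for all $s\in(0,1)$.

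We use the normalization
$$\Ds v(x)=\mathrm{P.V.}\int_{\re^2}(v(x)-v(y))K(x-y)\,dy,\qquad K(z)=|z|^{-2-2s}.$$
By a \emph{test function} we mean a Lipschitz function with compact support.

\begin{defin}
The second variation of the energy at a solution $u$ of \eqref{eq} is
$$Q(\varphi)=\frac12\iint(\varphi(x)-\varphi(y))^2K(x-y)\,dx\,dy-\int f'(u)\varphi^2\,dx.$$
The solution is \emph{stable} in an open set if $Q\ge0$ on the test functions supported there. Its \emph{Morse index} is the supremum of the dimensions of the spaces of test functions on which $Q$ is negative definite.
\end{defin}

Throughout the paper $f$ is smooth and, for some $t_0\in(-1,1)$,
\begin{equation}\label{h1}
\{f=0\}\cap[-1,1]=\{-1,t_0,1\},\quad f'(\pm1)<0<f'(t_0),\quad \int_{-1}^1f=0.
\end{equation}
Then $W(t)=\int_t^1f$ is a double-well potential. Solutions of \eqref{eq} are smooth, with bounded derivatives of all orders. In some statements we also assume that
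\begin{equation}\label{h2}
f\text{ is odd.}
\end{equation}

Let $s_*$ be the only root in $(0,1/2)$ of
\begin{equation}\label{sstar}
\frac{\Gamma(1+s)^2}{\Gamma(2+2s)}\Big(\frac1{\cos\pi s}-1\Big)=\frac2{1+2s}+\frac{\Gamma(\frac{1+s}2)^2}{\Gamma(1+s)}.
\end{equation}
Numerically, $s_*=0.458\ldots$ Our main result is the following.

\begin{teo}\label{main}
Let $f$ satisfy \eqref{h1} and \eqref{h2}, and let $0<s<1$.

Then, all the solutions of \eqref{eq} with finite Morse index are one-dimensional if and only if $s<s_*$.
\end{teo}

We deduce it from two more precise results. We use polar coordinates $(r,\theta)$. For an integer $k\ge1$ we define
\begin{equation}\label{Lk}
\Lambda_k(s)=\sum_{j=0}^{2k-1}\int_\re\frac{(-1)^j\cosh((1-s)\tau)-1}{\big(2\cosh\tau-2\cos(j\pi/k)\big)^{1+s}}\,d\tau .
\end{equation}
This number is finite for $s<1/2$ and equals $+\infty$ for $s\ge1/2$. It plays the role of the constant in the Hardy-type stability criterion of D\'avila, del Pino, and Wei \cite{DPW} for Lawson cones. We will see that $\Lambda_k$ decreases with $k$, and that \eqref{sstar} is the equation $\Lambda_2(s)=0$.

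\begin{defin}
A \emph{cone with $2k$ rays} is a function $\chi:\re^2\to\{-1,1\}$ which depends only on $\theta$ and has exactly $2k$ jumps. A \emph{blow-down} of $u$ is a limit in $L^1_{\rm loc}$ of $u_R(x)=u(Rx)$ along a sequence $R\to\infty$. We say that $u$ has \emph{$2k$ ends} if $\{u_R\}_{R\ge1}$ is precompact in $L^1_{\rm loc}$ and all the blow-downs are cones with $2k$ rays.
\end{defin}

\begin{teo}\label{ends}
Let $f$ satisfy \eqref{h1}, let $s<1/2$, and let $u$ be a nonconstant solution of \eqref{eq} with finite Morse index.

Then, $u$ has $2k$ ends for some $k\ge1$ with $\Lambda_k(s)\ge0$. Moreover, $k=1$ if and only if $u$ is one-dimensional.
\end{teo}

As in the instability proofs for saddle solutions by Cabr\'e and Terra \cite{CT} and by Cinti \cite{Ci}, we test the second variation with a derivative of the solution multiplied by an almost optimal function for a Hardy inequality. Here the derivative is $\partial_\theta u$. We then need to know that equally spaced rays form the most stable configuration. For this we write the interaction between two rays as a superposition of exponentials, and use an inequality of the kind given by reflection positivity in the work of Giuliani, Lebowitz, and Lieb \cite{GLL}.

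The next theorem shows that the condition $\Lambda_k(s)\ge0$ is sharp, including the case of equality.

\begin{teo}\label{saddle}
Let $f$ satisfy \eqref{h1} and \eqref{h2}, let $0<s<1$, and let $k\ge2$.

Then, there exists a solution of \eqref{eq} with $2k$ ends, whose blow-down is $\sgn(\sin k\theta)$, and whose Morse index is finite if and only if $\Lambda_k(s)\ge0$. In particular, the index is finite for all $k$ when $s\ge1/2$.
\end{teo}

For $k=2$ the existence of a saddle solution is known; see \cite{Ci,FSP}. The main point of Theorem \ref{saddle} is the finiteness of the index. It does not follow from the stability of the limit cone, since it is a lower bound for $Q$ on all test functions, and the cone is only weakly stable when $\Lambda_k(s)=0$. Our proof uses no expansion of $u$ near its ends. We write $Q$ as a Dirichlet form with weight $|\partial_\theta u|$ and discard the interactions at short distance. What remains depends only on how the mass of $|\partial_\theta u|$ is distributed on each circle.

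\begin{cor}\label{count}
Let $f$ satisfy \eqref{h1} and \eqref{h2}, and let $s<1/2$. Set $N(s)=\max\{2k:\Lambda_k(s)\ge0\}$.

Then, the numbers of ends of the nonconstant solutions of \eqref{eq} with finite Morse index are exactly $2,4,\dots,N(s)$. Moreover, $N(s)\sqrt{1-2s}\to1$ as $s\uparrow1/2$.
\end{cor}

Our last result shows that the same threshold appears for nonlinearities which are not odd.

\begin{teo}\label{family}
Let $f$ satisfy \eqref{h1}, let $s<1/2$, and let $c\in(-1,1)$, $c\ne t_0$.

Then, there exists a solution $u$ of \eqref{eq} with $u(0)=c$ which is even in $x_1$ and in $x_2$, increasing in $|x_1|$, decreasing in $|x_2|$, and whose only blow-down is $\sgn(x_1^2-x_2^2)$. Its Morse index is finite if $s>s_*$ and infinite if $s<s_*$.
\end{teo}

The origin is the only critical point of these solutions, so they are pairwise noncongruent. In the classical family of four-ended solutions \cite{KLP} the angle between the ends varies, whereas here it is always a right angle. We do not compute the value of the index. When $f$ is not odd, we leave open the cases $s=s_*$ and $s\ge1/2$.

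The contents of the remaining sections are the following.
\begin{itemize}
\item Section 2 collects some facts on the second variation and two maximum principles.
\item Section 3 deals with the interaction between rays and the constants $\Lambda_k$.
\item In section 4 we study blow-downs and prove Theorem \ref{ends}.
\item Section 5 contains a criterion for the finiteness of the Morse index.
\item In section 6 we prove Theorems \ref{saddle} and \ref{main}, and Corollary \ref{count}.
\item In section 7 we prove Theorem \ref{family}.
\end{itemize}

\section{The second variation and maximum principles}

Let $u$ be a solution of \eqref{eq}. A \emph{Jacobi field} is a smooth function $w$ such that $\int|w|(1+|y|)^{-2-2s}dy<\infty$ and $\Ds w=f'(u)w$. The derivatives $\partial_{x_i}u$ are Jacobi fields. Since rotations commute with $\Ds$, so is $\partial_\theta u$ whenever it satisfies the integrability condition.

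We will use the ground state representation and the localization formula; see for instance \cite{FLS}. If $w$ is a Jacobi field and $\zeta$ is a test function, then
\begin{equation}\label{gs}
Q(\zeta w)=\frac12\iint w(x)w(y)(\zeta(x)-\zeta(y))^2K(x-y)\,dx\,dy .
\end{equation}
This follows by multiplying the equation for $w$ by $\zeta^2w$, and it does not require $w$ to have a sign. If $\zeta_1,\zeta_2$ are Lipschitz and $\zeta_1^2+\zeta_2^2=1$, expanding the squares gives
\begin{equation}\label{ims}
Q(\varphi)=Q(\zeta_1\varphi)+Q(\zeta_2\varphi)-\iint\varphi(x)\varphi(y)E(x,y)\,dx\,dy,
\end{equation}
where $E(x,y)=\frac12\sum_i(\zeta_i(x)-\zeta_i(y))^2K(x-y)$.

Functions with disjoint supports are not $Q$-orthogonal, so the next fact needs a proof. Its first step is a form of the almost stability of \cite{CFS}.

\begin{lem}\label{outside}
A solution with finite Morse index is stable outside some ball.
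\end{lem}

\begin{proof}
Let $e_1,\dots,e_m$ span a negative subspace of maximal dimension, with $Q(e_i,e_j)=-\delta_{ij}$ and with supports in $B_\rho$. Let $\psi$ be supported outside $B_{2\rho}$, and set $I(\psi)=\int|\psi||y|^{-2-2s}dy$. The function $\psi+\sum_iQ(\psi,e_i)e_i$ is $Q$-orthogonal to all the $e_i$, and hence $Q$ is nonnegative on it. That is,
\begin{equation}\label{almost}
Q(\psi)\ge-\sum_iQ(\psi,e_i)^2\ge-CI(\psi)^2 .
\end{equation}
Suppose that the lemma is false, and let $R>2\rho$. There are $R'>R$ and test functions $\varphi_1$ and $\varphi_2$, supported in $\{R<|x|<R'\}$ and in $\{|x|>R'\}$, with $Q(\varphi_i)<0$. Since $Q(|\varphi|)\le Q(\varphi)$, we may take $\varphi_i\ge0$ and $I(\varphi_i)=1$. Then
$$Q(\varphi_1+\varphi_2)\le-2\iint\frac{\varphi_1(x)\varphi_2(y)}{(2|y|)^{2+2s}}\,dx\,dy\le-2^{-1-2s}R^{2+2s}.$$
For large $R$ this contradicts \eqref{almost}.
\end{proof}

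Fix $M>\max_{[-1,1]}|f'|$, and let $\Res$ be the convolution kernel of $(\Ds+M)^{-1}$. It has mass $1/M$ and Fourier transform $(M+c_s|\xi|^{2s})^{-1}$, with $c_s>0$. By subordination, $\Res$ and $K$ are positive superpositions of centered Gaussians.

Let $T$ be an open sector of opening $\pi/k$, $k\ge1$, with vertex at the origin. The reflections in its sides generate a group $\mathcal G_T$ of order $2k$. We say that $v$ is \emph{$T$-odd} if $v\circ g=(\det g)v$ for all $g\in\mathcal G_T$.

\begin{lem}\label{odd}
For distinct $x,y\in T$ we have
$$K_T(x,y):=\sum_{g\in\mathcal G_T}(\det g)K(x-gy)>0 .$$
If $v$ is bounded, $T$-odd, and nonnegative in $T$, then so is $\Res*v$. A $T$-odd Jacobi field which is nonnegative in $T$ is either positive in $T$ or identically zero.
\end{lem}

\begin{proof}
For a Gaussian in place of $K$, the alternating sum is the Dirichlet heat kernel of $T$, which is positive. Superposition gives the first two assertions. If the Jacobi field $w$ vanishes at $x\in T$, then $0=\Ds w(x)=-\int_Tw(y)K_T(x,y)\,dy$, and so $w\equiv0$.
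\end{proof}

\begin{lem}\label{decay}
Let $v$ be smooth and satisfy $\Ds v+c(\cdot)v=0$ in $B_{2\rho}(x)$, where $c(\cdot)\ge c_0>0$. Then,
$$|v(x)|\le C\rho^{-2s}\sup_{B_{2\rho}(x)}|v|+C\int_{|y-x|>2\rho}|v(y)|K(x-y)\,dy,$$
with $C$ depending only on $s$ and $c_0$.
\end{lem}

\begin{proof}
We may assume $v(x)>0$. Let $m$ be the supremum above. Take $b(y)=mb_0((y-x)/\rho)$, where $b_0$ is smooth, $0\le b_0\le1$, $b_0(0)=0$, and $b_0=1$ outside $B_1$. The function $v\mathbf 1_{B_{2\rho}(x)}-b$ attains its maximum at a point $y_0\in B_\rho(x)$, and $v(y_0)\ge v(x)$. At that point $\Ds(v\mathbf 1_{B_{2\rho}(x)})\ge\Ds b\ge-Cm\rho^{-2s}$. The estimate follows from $c_0v(y_0)\le-\Ds v(y_0)$.
\end{proof}

\section{The interaction between rays}

In this section $s<1/2$. We set
$$q_\theta(\tau)=(2\cosh\tau-2\cos\theta)^{-1-s}.$$
For points $x,y$ with polar coordinates $(e^t,\theta)$ and $(e^{t'},\theta')$, we have
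\begin{equation}\label{polar}
K(x-y)=e^{-(1+s)(t+t')}q_{\theta'-\theta}(t'-t).
\end{equation}
Define, for $\theta\notin2\pi\mathbb Z$,
$$A_0(\theta)=\int_\re q_\theta\,d\tau,\qquad A_1(\theta)=\int_\re\cosh((1-s)\tau)\,q_\theta\,d\tau,$$
and let $H=\int_\re(\cosh((1-s)\tau)-1)q_0\,d\tau$. To a cone $\chi$ with rays at the angles $\theta_1<\dots<\theta_{2k}<\theta_1+2\pi$ we associate the number
\begin{equation}\label{Lchi}
\Lambda(\chi)=2kH+\sum_{i\ne j}\big[(-1)^{i-j}A_1(\theta_i-\theta_j)-A_0(\theta_i-\theta_j)\big].
\end{equation}
For equally spaced rays, $\Lambda(\chi)=2k\Lambda_k$.

\begin{lem}\label{mixture}
For $\lambda>0$, let $e_\lambda(\theta)=\sum_{m\in\mathbb Z}e^{-\lambda|\theta+2\pi m|}$. There exist positive functions $\alpha_0,\alpha_1$ such that
$$A_i(\theta)=\int_0^\infty e_\lambda(\theta)\alpha_i(\lambda)\,d\lambda\qquad\text{for }0<\theta<2\pi,\ i=0,1.$$
\end{lem}

\begin{proof}
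For $a=s$ and $a=1$ consider
$$\Psi(z)=\int_0^\infty\rho^a(1+\rho e^z)^{-1-s}(1+\rho e^{-z})^{-1-s}\,d\rho,$$
which is holomorphic for $|\operatorname{Im}z|<\pi$. The change $\rho=e^\tau$ shows that $\Psi(i(\pi-\theta))$ equals $A_0(\theta)$ if $a=s$, and $A_1(\theta)$ if $a=1$. In the variables $\rho e^z$ and $\rho e^{-z}$, the Fourier transform of $\Psi$ splits into two conjugate Beta integrals:
$$\int_\re\Psi(z)e^{i\lambda z}dz=\frac12\Big|\mathrm B\Big(\frac{a+1+i\lambda}2,\,1+s-\frac{a+1+i\lambda}2\Big)\Big|^2=:m_a(\lambda).$$
The function $m_a$ is positive and even, and it is $O(|\lambda|^{2s}e^{-\pi|\lambda|})$ at infinity by Stirling's formula. By Fourier inversion and analytic continuation,
$$\Psi(i(\pi-\theta))=\frac1\pi\int_0^\infty m_a(\lambda)\cosh(\lambda(\pi-\theta))\,d\lambda .$$
It remains to note that $\cosh(\lambda(\pi-\theta))=\sinh(\pi\lambda)e_\lambda(\theta)$ for $0<\theta<2\pi$.
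\end{proof}

\begin{prop}\label{equal}
The sequence $\Lambda_k$ is decreasing and tends to $-\infty$. If $\chi$ is a cone with $2k$ rays and $\Lambda(\chi)\ge0$, then $\Lambda_k\ge0$, and the angles between the rays of $\chi$ are bounded below by a positive constant depending only on $s$.
\end{prop}

\begin{proof}
Extend the angles by $\theta_{j+2k}=\theta_j+2\pi$, and let $d_j=\theta_{j+1}-\theta_j$. We claim that
\begin{align}
\sum_{i,j=1}^{2k}e_\lambda(\theta_i-\theta_j)&\ge2k\coth\frac{\pi\lambda}{2k},\label{c1}\\
Z:=\sum_{i,j=1}^{2k}(-1)^{i-j}e_\lambda(\theta_i-\theta_j)&\le2k\tanh\frac{\pi\lambda}{2k}.\label{c2}
\end{align}
Summing geometric series, we see that both are equalities for equally spaced rays.

The left-hand side of \eqref{c1} is $\sum_{n\in\mathbb Z}\sum_{i=1}^{2k}e^{-\lambda|\theta_{i+n}-\theta_i|}$. The average over $i$ of $|\theta_{i+n}-\theta_i|$ is $|n|\pi/k$, so \eqref{c1} follows from Jensen's inequality.

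For \eqref{c2}, let $v=\sum_{j=1}^{2k}(-1)^je_\lambda(\cdot-\theta_j)$. On the circle it solves $-v''+\lambda^2v=2\lambda\sum_j(-1)^j\delta_{\theta_j}$. Hence
$$2\lambda Z=\int_0^{2\pi}(v'^2+\lambda^2v^2),\qquad Z=\frac12\sum_{j=1}^{2k}(-1)^j\big(v(\theta_j)-v(\theta_{j+1})\big).$$
On each interval we have
$$|v(\theta_j)-v(\theta_{j+1})|^2\le\frac2\lambda\tanh\frac{\lambda d_j}2\int_{\theta_j}^{\theta_{j+1}}(v'^2+\lambda^2v^2),$$
since the extremal function is a hyperbolic sine centered at the midpoint. The Cauchy--Schwarz inequality now gives $Z\le\sum_j\tanh(\lambda d_j/2)$, and \eqref{c2} follows by concavity.

The diagonal terms in \eqref{c1} and \eqref{c2} do not depend on the angles. Thus, by Lemma \ref{mixture}, each of the two sums
$$\sum_{i\ne j}(-1)^{i-j}A_1(\theta_i-\theta_j),\qquad-\sum_{i\ne j}A_0(\theta_i-\theta_j)$$
is largest for equally spaced rays. In particular $\Lambda(\chi)\le2k\Lambda_k$. We also obtain
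$$\Lambda_k=H-\int_0^\infty\Big[\Big(\coth\pi\lambda-\tanh\frac{\pi\lambda}{2k}\Big)\alpha_1+\Big(\coth\frac{\pi\lambda}{2k}-\coth\pi\lambda\Big)\alpha_0\Big]d\lambda,$$
which decreases to $-\infty$ by monotone convergence.

If $\Lambda(\chi)\ge0$, it follows that $\Lambda_k\ge0$ and that $k$ is bounded in terms of $s$. The first of the two sums is then bounded above, and \eqref{Lchi} gives $A_0(d_j)\le C(s)$ for all $j$. Since $A_0(\theta)\to\infty$ as $\theta\to0$, the $d_j$ are bounded below.
\end{proof}

\begin{lem}\label{values}
We have $\Lambda_1(s)>0$. The function $\Lambda_2$ is increasing in $(0,1/2)$, and it has a unique zero $s_*$, given by \eqref{sstar}. Finally, $N(s)\sqrt{1-2s}\to1$ as $s\uparrow1/2$.
\end{lem}

\begin{proof}
Let $\beta=\Gamma(1+s)^2/\Gamma(2+2s)$. With $\rho=e^{-|\tau|}$ and $b=-1-2s$,
$$H=\int_0^1(\rho+\rho^{2s-1}-2\rho^s)(1-\rho)^{b-1}d\rho=\mathrm B(2,b)+\mathrm B(2s,b)-2\mathrm B(1+s,b).$$
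The last equality holds by analytic continuation in $b$ to $\operatorname{Re}b>-2$, because the first factor has a double zero at $\rho=1$. Here $\mathrm B(2s,b)=0$, and the reflection formula for $\Gamma$ gives
$$H=\frac1{2s(1+2s)}+\frac\beta{\cos\pi s}.$$
The same change of variables gives
$$A_0(\pi)=\beta,\quad A_1(\pi)=\frac1{2s(1+2s)},\quad A_0(\tfrac\pi2)=\tfrac12\mathrm B(\tfrac{1+s}2,\tfrac{1+s}2),\quad A_1(\tfrac\pi2)=\frac1{2s}.$$
Therefore
$$\Lambda_1=\beta\Big(\frac1{\cos\pi s}-1\Big),\qquad\Lambda_2=\Lambda_1-\frac2{1+2s}-\mathrm B(\tfrac{1+s}2,\tfrac{1+s}2).$$
The function $\beta=\int_0^1(t(1-t))^sdt$ is log-convex, so $(\log\beta)'\ge(\log\beta)'(0)=-2$. The logarithmic derivative of $1/\cos\pi s-1$ is $\pi\cot(\pi s/2)/\cos\pi s>\pi$. Hence $\Lambda_1$ is increasing, and so are the other two terms of $\Lambda_2$. Since $\Lambda_2$ goes from $-2-\pi$ to $+\infty$, it has exactly one zero.

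For the last assertion we write
$$\Lambda_k=H+\sum_{j=1}^{2k-1}(-1)^j(A_1-A_0)\Big(\frac{j\pi}k\Big)-2\sum_{\substack{0<j<2k\\ j\text{ odd}}}A_0\Big(\frac{j\pi}k\Big).$$
Let $1/4\le s<1/2$ and $0<\theta\le\pi$. Then $0\le A_1-A_0\le C(1+|\log\theta|)$, so the first sum is $O(k)$. Moreover $\theta^{1+2s}A_0(\theta)$ is bounded, and it tends to $\int_\re(1+t^2)^{-3/2}dt=2$ as $\theta\to0$ and $s\to1/2$. The sum of $j^{-2}$ over odd $j>0$ is $\pi^2/8$. Thus, as $k\to\infty$ and $s\to1/2$,
$$\Lambda_k=\frac{1+o(1)}{4(1-2s)}-(1+o(1))k^{1+2s}.$$
If $k\sqrt{1-2s}\to a>0$, then $(1-2s)\Lambda_k\to1/4-a^2$. We conclude by the monotonicity in $k$.
\end{proof}

\section{Blow-downs and the number of ends}

In this section $s<1/2$. We will use three known results on solutions of \eqref{eq}. Note that $|u|<1$ for nonconstant solutions, by the strong maximum principle.

\begin{teo}[{\cite[Theorem 2.1]{CCS}}]\label{BV}
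If $|u|<1$ and $u$ is stable in $B_{2\rho}(x)$, then $\int_{B_\rho(x)}|\nabla u|\le C\rho$, where $C$ depends only on $s$.
\end{teo}

\begin{teo}[{\cite[Theorem 1.2]{DSV}}]\label{flat}
Fix $\kappa>0$ such that $f'(t)<0$ for $1-\kappa\le|t|\le1$. Assume that there are $a(R)\downarrow0$ and unit vectors $e_R$ such that, for all large $R$,
$$\pm u>1-\kappa\quad\text{in }B_R\cap\{\pm e_R\cdot x\ge a(R)R\}.$$
Then, $u$ is one-dimensional.
\end{teo}

The statement in \cite{DSV} assumes the existence of an increasing one-dimensional solution from $-1$ to $1$. This holds under \eqref{h1}; see \cite{CSi}.

Let $U(x,x_3)$ be the extension of $u$ to $\re^3_+$ of Caffarelli and Silvestre \cite{CS}, and let $B^+_\rho(x)$ be the half-ball centered at $(x,0)$.

\begin{teo}[\cite{CC,MSW}]\label{mono}
For a suitable constant $d_s>0$, the function
$$\Phi_x(\rho)=\rho^{2s-2}\Big(\frac{d_s}2\int_{B^+_\rho(x)}x_3^{1-2s}|\nabla U|^2+\int_{B_\rho(x)}W(u)\Big)$$
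satisfies $\Phi_x'(\rho)\ge d_s\rho^{2s-2}\int_{\partial B_\rho^+(x)\cap\{x_3>0\}}x_3^{1-2s}(\partial_\nu U)^2$.
\end{teo}

We also recall from \cite{CRS,MSW} that the weighted Dirichlet integral in $B_\rho^+$ of the extension of a bounded function $v$ is at most $C\int_{B_{2\rho}}\int_{\re^2}(v(x)-v(y))^2K(x-y)\,dy\,dx$.

The next lemma follows the analysis of \cite{CCS}. We include the proof because we need it without global stability.

\begin{lem}\label{blow}
Let $u$ be a nonconstant solution of \eqref{eq} such that
\begin{enumerate}
\item[(a)] $\int_{B_\rho(x)}|\nabla u|\le C\rho$ for all $x\in\re^2$ and $\rho>0$;
\item[(b)] no sequence $u(x_j+\cdot)$ with $|x_j|\to\infty$ converges locally uniformly to $t_0$.
\end{enumerate}
Then, every sequence $R\to\infty$ has a subsequence along which $u_R$ converges to a cone $\chi$ with $2k\ge2$ rays, in $L^1_{\rm loc}$ and locally uniformly away from the rays. At every point $x\ne0$ of the rays,
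\begin{equation}\label{H0}
\mathrm{P.V.}\int\chi(y)K(x-y)\,dy=0 .
\end{equation}
\end{lem}

\begin{proof}
The functions $u_R$ satisfy (a) with the same constant. Hence a subsequence converges in $L^1_{\rm loc}$ to some $\chi\in BV_{\rm loc}$, and
$$\int_{B_\rho}|u_R(x+z)-u_R(x)|\,dx\le C\rho\min\{|z|,\rho\}.$$
Let $J_\rho(v)=\int_{B_\rho}\int_{\re^2}|v(x)-v(y)|K(x-y)\,dy\,dx$. Since $2s<1$, dominated convergence in $z$ and the equation give
\begin{equation}\label{J}
J_\rho(u_R-\chi)\to0,\qquad R^{2s}\int_{B_\rho}|f(u_R)|\le J_\rho(u_R)\le C\rho^{2-2s}.
\end{equation}
In particular, the extensions of $u_R$ converge locally in energy to the extension $X$ of $\chi$.

Next we show that the potential energy disappears in the limit. Given a small $\delta>0$, there is $L$ such that $\int_{B_L(x)}|\nabla u|\ge1/L$ whenever $|x|\ge L$ and $|u(x)|\le1-\delta$. Otherwise, translates of $u$ would converge to a constant solution in $(-1,1)$, against (b). Integrating in $x$ and using (a), we get $|\{|u|\le1-\delta\}\cap B_R|\le C_\delta R$ for $R\ge1$. Outside this set $W(u)\le C\delta|f(u)|$. Thus, by \eqref{J},
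$$R^{2s}\int_{B_\rho}W(u_R)\le C\delta\rho^{2-2s}+C_\delta\,\rho R^{2s-1}$$
for large $R$. Hence the left-hand side tends to $0$, and $|\chi|=1$ a.e.

It follows that $\Phi_0$ has a finite limit at infinity, namely the energy of $X$ in $B_1^+$. By Theorem \ref{mono}, the radial derivative of $X$ vanishes. So $\chi$ depends only on $\theta$, and it has finitely many jumps because it belongs to $BV_{\rm loc}$. If $\chi$ were constant, then $\Phi_0\equiv0$ and $u$ would be constant.

Let $x$ be a point near which $\chi$ is constant. Suppose that $|u_R(x_R)|\le1-\delta$ along a subsequence, with $x_R\to x$. The gradient bound for $u$ gives $\Phi_{Rx_R}(1)\ge c(\delta)>0$. On the other hand $|\nabla X|\le Cx_3^{2s-1}$ near $(x,0)$, so that $\lim_R\Phi_{Rx_R}(\rho R)\le C\rho^{4s}$ for small $\rho$. This contradicts the monotonicity. Hence $|u_R|\to1$, and therefore $u_R\to\chi$, locally uniformly away from the rays.

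Finally, let $Y$ be a smooth vector field with compact support. Multiplying the equation for $u_R$ by $Y\cdot\nabla u_R$, we obtain
$$\frac14\iint(u_R(x)-u_R(y))^2\,b_Y(x,y)K(x-y)\,dx\,dy+R^{2s}\int W(u_R)\dive Y=0,$$
where
$$b_Y(x,y)=\dive Y(x)+\dive Y(y)-(2+2s)\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}$$
is bounded. In the limit, $\{\chi=1\}$ is stationary for the fractional perimeter of order $2s$. The first variation formula \cite[Theorem 6.1]{FFMMM}, applied near a regular point, gives \eqref{H0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
By Lemma \ref{outside}, $u$ is stable outside a ball $B_{R_0}$. Theorem \ref{BV} gives (a) when $|x|>R_0+2\rho$. Covering dyadic annuli, we get (a) for the balls centered at the origin. The remaining cases follow by inclusion if $\rho\ge1$, and from the gradient bound if $\rho<1$. A limit of translates going to infinity is stable in $\re^2$. The constant $t_0$ is not, since $f'(t_0)>0$. Thus (b) holds and Lemma \ref{blow} applies.

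Let $\chi$ be a blow-down, with rays at $\theta_1<\dots<\theta_{2k}$. We claim that
\begin{equation}\label{claim}
\Lambda(\chi)\ge0 .
\end{equation}
Let $w_R=\partial_\theta u_R$. By (a), $\int_{B_\rho(x)}|w_R|\le C\rho(|x|+\rho)$. In particular $\partial_\theta u$ is a Jacobi field. If $\zeta\in C_c^\infty(\re^2\setminus\{0\})$ and $R$ is large, stability and \eqref{gs} give
$$\iint w_R(x)w_R(y)(\zeta(x)-\zeta(y))^2K(x-y)\,dx\,dy\ge0 .$$
Uniformly in $R$, the pairs with $|x-y|<\delta$ contribute $O(\delta^{1-2s})$, and those with $|x|+|y|>1/\delta$ contribute $O(\delta^{2s})$. We can therefore pass to the limit and replace $w_R\,dx$ by its weak limit $\partial_\theta\chi$. On the $j$-th ray this is the measure $2\epsilon_jr\,dr$, where the signs $\epsilon_j$ alternate.

Choose $\zeta$ equal to $\epsilon_jr^{s-1}g(\log r)$ on the $j$-th ray, with $g\in C_c^\infty(\re)$. Write $g=g(t)$, $\tilde g=g(t+\tau)$, and $q_{ij}=q_{\theta_i-\theta_j}(\tau)$. By \eqref{polar},
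$$\sum_{i,j}\iint\Big[\epsilon_i\epsilon_j\big(e^{(1-s)\tau}g^2+e^{-(1-s)\tau}\tilde g^2\big)-2g\tilde g\Big]q_{ij}\,dt\,d\tau\ge0 .$$
Integrating first in $t$, this reads
$$\Lambda(\chi)\int g^2\,dt+\frac12\sum_{i,j}\iint(g-\tilde g)^2q_{ij}\,dt\,d\tau\ge0 .$$
Take $g(t)=g_0(t/L)$ with $g_0\not\equiv0$. The first integral is proportional to $L$, and the second term is $O(1/L)$. Letting $L\to\infty$ proves \eqref{claim}.

By Proposition \ref{equal}, $\Lambda_k\ge0$ and the rays of all the blow-downs are uniformly separated. Hence the number of rays is a continuous function on the set of blow-downs. This set is connected, being the limit set of the continuous precompact curve $R\mapsto u_R$ in $L^1_{\rm loc}$. So $k$ is the same for all the blow-downs, and $u$ has $2k$ ends.

If $u$ is one-dimensional, then $k=1$. Conversely, let $k=1$. By comparison with a half-plane, a sector satisfies \eqref{H0} only if its opening is $\pi$. Thus all the blow-downs are of the form $\sgn(e\cdot x)$. The uniform convergence in Lemma \ref{blow} gives the hypothesis of Theorem \ref{flat}, and $u$ is one-dimensional.
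\end{proof}

\section{A criterion for finite Morse index}

In this section $0<s<1$ and $k\ge2$. We set
$$\theta_j=\frac{j\pi}k,\qquad T_j=\Big\{|\theta-\theta_j|<\frac\pi{2k}\Big\},\qquad\chi_k=\sgn(\sin k\theta),$$
and we denote by $d(x)$ the distance from $x$ to the rays $\{\theta=\theta_j\}$, $0\le j<2k$.

\begin{prop}\label{criterion}
Let $u$ be a solution of \eqref{eq} with $(-1)^j\partial_\theta u>0$ in $T_j$ for all $j$. Assume one of the following:
\begin{enumerate}
\item[(i)] $0<\Lambda_k(s)\le+\infty$, and $u_R\to\chi_k$ locally uniformly in $\{d>0\}$ as $R\to\infty$;
\item[(ii)] $\Lambda_k(s)=0$, and $|u-\chi_k|\le Cd^{-2s}$.
\end{enumerate}
Then, $u$ has finite Morse index.
\end{prop}

We keep these hypotheses throughout the section. Let $V=|\partial_\theta u|$. Its integral in $\theta$ over each arc of $T_j$ is at most $2$. Hence
\begin{equation}\label{mass}
\int_{B_\rho(x)}V\le C\rho(|x|+\rho),
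\end{equation}
and $\partial_\theta u$ is a Jacobi field.

We fix $\kappa=s/10$ and $\gamma=\kappa/10$. We will work in neighborhoods of the rays of width $\ell=\ell(r)$, and with an exponent $\delta$, given by
\begin{align*}
\ell&=\varepsilon r,&\delta&=0&&\text{in case (i)},\\
\ell&=r^{1-\kappa},&\delta&=\gamma(1-2s)/2&&\text{in case (ii)}.
\end{align*}
The small constant $\varepsilon$ is chosen in the next lemma. Note that $s<1/2$ in case (ii).

\begin{lem}\label{layer}
There are $\varepsilon,c,R>0$ such that
$$Q(\varphi)\ge c\int\frac{\varphi^2}{r^{2s+\delta}V}$$
for every test function $\varphi$ supported in $\{d\le2\ell,\ r\ge R\}$.
\end{lem}

\begin{proof}
We take $\varepsilon$ small and $R$ large, so that the support lies in the union of the sectors $|\theta-\theta_j|\le\pi/(4k)$. Write $\varphi=V\eta$, and let $\sigma=(-1)^j$ in $T_j$. By \eqref{gs},
\begin{multline*}
Q(\varphi)=\frac12\iint\Big[\sigma(x)\sigma(y)\big(\eta(x)^2+\eta(y)^2\big)-2\eta(x)\eta(y)\Big]\\
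\times V(x)V(y)K(x-y)\,dx\,dy .
\end{multline*}
Let $\mathcal D$ be the symmetric set of the pairs $(x,y)$ which lie in the same sector $T_j$ and satisfy
$$\big|\log(|y|/|x|)\big|<\begin{cases}\tau_0&\text{in case (i)},\\ \max\{|x|,|y|\}^{-\gamma}&\text{in case (ii)}.\end{cases}$$
The constant $\tau_0>0$ is fixed below. The integrand is nonnegative on $\mathcal D$, and we discard that part of the integral.

Let $h=r^{s-1}g(\log r)$, where $g=1$ in case (i) and $g(t)=(1-e^{-\delta t})_+$ in case (ii). Outside $\mathcal D$ we use
$$2\eta(x)\eta(y)\le\eta(x)^2\frac{h(y)}{h(x)}+\eta(y)^2\frac{h(x)}{h(y)},$$
with $\eta^2/h=0$ where $\eta=0$. We obtain $Q(\varphi)\ge\int V\eta^2P$, where
$$P(x)=\int_{\{y:(x,y)\notin\mathcal D\}}\Big[\sigma(x)\sigma(y)-\frac{h(y)}{h(x)}\Big]V(y)K(x-y)\,dy .$$
It is enough to show that $P\ge cr^{-2s-\delta}$ on $\{d\le2\ell,\ r\ge R\}$.

We may suppose that $x\in T_0$. Let $r=e^t$ and $\vartheta$ be its polar coordinates. Writing $|y|=re^\tau$ and using \eqref{polar}, we find
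\begin{equation}\label{P}
r^{2s}P(x)=\sum_{j=0}^{2k-1}\int^*\Big[(-1)^je^{(1-s)\tau}-\frac{g(t+\tau)}{g(t)}\Big]I_j(\tau)\,d\tau,
\end{equation}
where
$$I_j(\tau)=\int_{|\theta-\theta_j|<\pi/(2k)}V(re^\tau,\theta)\,q_{\theta-\vartheta}(\tau)\,d\theta .$$
The star means that, for $j=0$, we omit the interval around $\tau=0$ which corresponds to $\mathcal D$. The bracket in \eqref{P} is bounded by $C(1+e^{(1-s)\tau})$.

\smallskip
{\sc Case} (i). Let $\Lambda^*$ be the expression \eqref{Lk} with the interval $|\tau|<\tau_0$ omitted from the term $j=0$. By monotone convergence, we can fix $\tau_0$ so that $\Lambda^*>0$.

For each $\tau$, the measure $V(re^\tau,\theta)\,d\theta$ on the $j$-th arc converges to $2\delta_{\theta_j}$ as $r\to\infty$. Moreover $I_j\le Ce^{-(1+s)|\tau|}$ on the domain of integration. By dominated convergence, and since $q_\theta$ is even, $r^{2s}P(x)\to2\Lambda^*$ as $r\to\infty$ and $\vartheta\to0$. This proves the bound for $\varepsilon$ small and $R$ large.

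\smallskip
{\sc Case} (ii). Now $|\vartheta|\le Cr^{-\kappa}$. The omitted interval is $(-r^{-\gamma},\tau_+)$, where $\tau_+e^{\gamma\tau_+}=r^{-\gamma}$. In particular $0\le r^{-\gamma}-\tau_+\le r^{-2\gamma}$. On the domain of integration we have $2\cosh\tau-2\cos(\theta-\vartheta)\ge cr^{-2\gamma}e^{|\tau|}$. Hence $q$ and $|\partial_\theta q|$ are bounded there by $Cr^{5\gamma}e^{-(1+s)|\tau|}$.

Let $\tau\ge-t/2$, that is, $|y|\ge r^{1/2}$. The measure $V(re^\tau,\theta)\,d\theta$ has mass at most $2$ on the $j$-th arc. By (ii), its mass on $|\theta-\theta_j|\le r^{-\kappa}$ is at least
$$2-C(r^{1/2-\kappa})^{-2s}\ge2-Cr^{-\kappa}.$$
Since $\kappa=10\gamma$, we deduce that
$$|I_j(\tau)-2q_{\theta_j}(\tau)|\le Cr^{-5\gamma}e^{-(1+s)|\tau|}.$$
In the same range of $\tau$,
$$\frac{g(t+\tau)}{g(t)}=1-\mu(e^{-\delta\tau}-1),\qquad\mu=\frac{r^{-\delta}}{1-r^{-\delta}}.$$
The range $\tau<-t/2$ contributes $O(r^{-1/2})$ to \eqref{P} and to the integral in the next formula. Therefore
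$$r^{2s}P(x)=2\sum_j\int^*\Big[(-1)^je^{(1-s)\tau}-1+\mu(e^{-\delta\tau}-1)\Big]q_{\theta_j}\,d\tau+O(r^{-5\gamma}).$$

For $j=0$ the integrand is $O(|\tau|^{-1-2s})$ near $\tau=0$, and its even part is $O(|\tau|^{-2s})$. Hence we may replace $\tau_+$ by $r^{-\gamma}$, take the even part, and restore the omitted interval, with a total error $O(r^{-\gamma(1-2s)})=O(r^{-2\delta})$. This gives
$$r^{2s}P(x)=2\Lambda_k+2\mu\sum_j\int_\re(\cosh\delta\tau-1)\,q_{\theta_j}\,d\tau+O(r^{-2\delta}).$$
Since $\Lambda_k=0$ and $\mu\ge r^{-\delta}$, the right-hand side is at least $cr^{-\delta}$ for large $r$.
\end{proof}

We now remove the restriction on the distance to the rays. Define
$$m=1+r^{2s+\delta}V,\qquad\mathcal N(\varphi)=\int\frac{\varphi^2}m .$$

\begin{lem}\label{exterior}
There are $c,R>0$ such that $Q(\varphi)\ge c\,\mathcal N(\varphi)$ for every test function which vanishes in $B_R$.
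\end{lem}

\begin{proof}
We only consider large $r$. Then $r^{1-\kappa}\le\ell\le r$ and $\delta\le\kappa$ in both cases.

Let $d(x)\ge\ell/2$. By hypothesis, $f'(u)\le-c_0<0$ in $B_{\ell/4}(x)$. We apply Lemma \ref{decay} to $\partial_\theta u$ a fixed number $n\ge1+1/(2s)$ of times, with $\rho=\ell/(8n)$, on shrinking balls centered at $x$. We start from $V\le Cr$. By \eqref{mass}, the tail term is at most $Cr\ell^{-1-2s}$ at each step. We get $V(x)\le Cr\ell^{-2sn}+Cr\ell^{-1-2s}\le Cr\ell^{-1-2s}$. Consequently,
\begin{equation}\label{m}
m\le Cr^{4\kappa}\qquad\text{in }\{d\ge\ell/2\}.
\end{equation}

Choose $\zeta_1,\zeta_2$ to be smooth functions of $d/\ell$ with $\zeta_1^2+\zeta_2^2=1$, such that $\zeta_1=1$ for $d\le\ell$ and $\zeta_2=1$ for $d\ge2\ell$. Then $|\nabla\zeta_i|\le C/\ell$. By Lemma \ref{layer}, and since $f'(u)\le-c_0$ on the support of $\zeta_2\varphi$,
$$Q(\zeta_1\varphi)+Q(\zeta_2\varphi)\ge c\int\frac{\zeta_1^2\varphi^2}{r^{2s+\delta}V}+c_0\int\zeta_2^2\varphi^2\ge c\,\mathcal N(\varphi).$$

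It remains to bound the last term of \eqref{ims}. If $E(x,y)\ne0$, one of the two points lies in $\{d\ge\ell\}$. By symmetry we may assume that it is $x$, and we write $r=|x|$, $\ell=\ell(r)$.

If $|x-y|\le\ell/8$, then \eqref{m} holds at both points and $E\le C\ell^{-2}|x-y|^{-2s}$. These pairs contribute at most
$$C\int_{\{d\ge\ell/2\}}\ell^{-2s}\varphi^2\le CR^{-2s+6\kappa}\mathcal N(\varphi).$$
For the other pairs we use $E\le CK$. By \eqref{mass}, $\int_{B_\rho(x)}m\le C\rho(r+\rho)^{1+2s+\delta}$. Summing over dyadic annuli,
$$\int_{|y-x|>\ell/8}K(x-y)^2m(y)\,dy\le Cr^{1+2s+\delta}\ell^{-3-4s}\le Cr^{-2-2s+8\kappa}.$$
By the Cauchy--Schwarz inequality and \eqref{m}, these pairs contribute at most
$$C\,\mathcal N(\varphi)\Big(\int_{|x|>R}r^{-2-2s+12\kappa}dx\Big)^{1/2}\le CR^{-s+6\kappa}\mathcal N(\varphi).$$
Since $6\kappa<s$, both errors are absorbed for large $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
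The weight $m$ is locally bounded, and $\int_{|y|>1}m|y|^{-4-4s}dy<\infty$ by \eqref{mass}. Hence, if $\zeta_2=1$ outside $B_\rho$, the last term of \eqref{ims} is bounded in absolute value by
\begin{equation}\label{err}
C\|\varphi\|^2_{L^2(B_{2\rho})}+C\|\varphi\|_{L^2(B_{2\rho})}\,\mathcal N(\varphi)^{1/2}.
\end{equation}

First take $\zeta_2=0$ in $B_R$ and $\rho=2R$, with $R$ as in Lemma \ref{exterior}. Let $D=B_{4R}$. By that lemma, \eqref{ims}, \eqref{err}, and Young's inequality, there is $C_1$ such that
\begin{equation}\label{Qplus}
Q^+(\varphi):=Q(\varphi)+C_1\|\varphi\|^2_{L^2(D)}\ge c\,\mathcal N(\varphi)
\end{equation}
for all test functions.

Next take another partition, with $\zeta_1=1$ in $D$ and $\rho=8R$. Formula \eqref{ims} also holds for $Q^+$, which is nonnegative. By \eqref{err}, $Q^+(\zeta_1\varphi)\le Q^+(\varphi)+C\mathcal N(\varphi)$. Together with \eqref{Qplus}, this gives
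$$\|\varphi\|^2_{H^s(D)}+\mathcal N(\varphi)\le CQ^+(\varphi).$$
On a space where $Q$ is negative definite, the right-hand side is at most $C\|\varphi\|^2_{L^2(D)}$. So the restriction to $D$ is injective on this space, and $\|\varphi\|_{H^s(D)}\le C\|\varphi\|_{L^2(D)}$ there. The embedding $H^s(D)\subset L^2(D)$ is compact. Hence the dimension is bounded by a constant which does not depend on the space.
\end{proof}

\section{Saddle solutions with $2k$ ends}

We construct the solution by monotone iteration from above, and we carry the sign of a derivative through the iteration. This is the scheme used for maximal saddle solutions in \cite{CT,Ci}. We keep the notation of the previous section, and we set $S=\{0<\theta<\pi/k\}$. The function $F(t)=f(t)+Mt$ is increasing in $[-1,1]$, with $F(\pm1)=\pm M$.

\begin{proof}[Proof of Theorem \ref{saddle}]
Define
$$v_0=\chi_k,\qquad v_{n+1}=\Res*F(v_n).$$
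These functions take values in $[-1,1]$. They are $S$-odd, and they are invariant under the reflections in the sides of $T_0$. Since $v_1\le1=v_0$ in $S$, Lemma \ref{odd} and induction give $0\le v_{n+1}\le v_n$ in $S$. The limit $u$ satisfies $u=\Res*F(u)$, and hence it solves \eqref{eq}.

Next we bound $u$ from below. Choose $\omega>0$ with $c_s\omega^{2s}=f'(0)/2$, and $a\in(0,1)$ with $f(t)\ge f'(0)t/2$ in $[0,a]$. For $x_0\in S$, let
$$\psi(x)=\frac1{2k}\sum_{g\in\mathcal G_S}(\det g)\,J_0(\omega|x-gx_0|),$$
where $J_0$ is the Bessel function. Then $\psi$ is $S$-odd and $|\psi|\le1$. It is a superposition of plane waves of frequency $\omega$, so $(M+f'(0)/2)\Res*\psi=\psi$.

If $v_n\ge a\psi$ in $S$, then also $v_n\ge a\psi_+$, and so $F(v_n)\ge(M+f'(0)/2)a\psi$ in $S$. By Lemma \ref{odd}, $v_{n+1}\ge a\psi$ in $S$. By induction, $u(x_0)\ge a\psi(x_0)$. Now $J_0(0)=1$, $J_0$ vanishes at infinity, and $|x_0-gx_0|\ge d(x_0)$ for $g\ne\mathrm{id}$. Hence there is $L$ such that
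$$u\ge\frac a{4k}\qquad\text{in }S\cap\{d\ge L\}.$$
In this set $f(u)\ge c_0(1-u)$ for some $c_0>0$. Lemma \ref{decay}, applied to $1-u$ with $\rho=d/4$, gives
\begin{equation}\label{rate}
|u-\chi_k|\le Cd^{-2s}.
\end{equation}
In particular, $u$ has $2k$ ends and its blow-down is $\chi_k$.

We claim that each $v_n$ is nondecreasing in $\theta$ in $T_0$. This is clear for $v_0$. Assume it for $v_n$. Let $0\le\phi\in C_c^\infty(T_0)$, extended as a $T_0$-odd function. Since $\Res$ is radial,
$$-2k\int_{T_0}v_{n+1}\partial_\theta\phi=-\int_{\re^2}F(v_n)\,\partial_\theta(\Res*\phi)=-2k\int_{T_0}F(v_n)\,\partial_\theta(\Res*\phi).$$
By Lemma \ref{odd}, $\Res*\phi$ is nonnegative in $T_0$ and vanishes on $\partial T_0$. Integrating by parts on each arc, we see that the last expression is nonnegative. This proves the claim.

Therefore $\partial_\theta u$ is $T_0$-odd and nonnegative in $T_0$. It satisfies \eqref{mass}, so it is a Jacobi field, and it is not identically zero by \eqref{rate}. By Lemma \ref{odd}, $(-1)^j\partial_\theta u>0$ in $T_j$.

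If $\Lambda_k(s)\ge0$, then \eqref{rate} and Proposition \ref{criterion} show that the Morse index is finite. If $\Lambda_k(s)<0$, then $s<1/2$ and the index is infinite by Theorem \ref{ends}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s<s_*$. By Lemma \ref{values} and Proposition \ref{equal}, $\Lambda_k(s)<0$ for all $k\ge2$. By Theorem \ref{ends}, every solution with finite Morse index is one-dimensional.

Let $s\ge s_*$. Then $\Lambda_2(s)\ge0$. The solution of Theorem \ref{saddle} with $k=2$ has finite Morse index and four ends, so it is not one-dimensional.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
By Proposition \ref{equal}, $\Lambda_k(s)\ge0$ if and only if $2k\le N(s)$. Theorem \ref{ends} excludes all larger numbers of ends. The increasing one-dimensional solution is stable by \eqref{gs}, and it has two ends. The other values are attained by Theorem \ref{saddle}. The behaviour of $N(s)$ was found in Lemma \ref{values}.
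\end{proof}

\section{A family of solutions with four ends}

In this section $s<1/2$ and we assume only \eqref{h1}. Let $\mathcal K$ be the set of continuous functions $z:\re^2\to[-1,1]$ which are even in each variable, nondecreasing in $|x_1|$, and nonincreasing in $|x_2|$. It is convex and closed under locally uniform convergence. Convolution with a centered Gaussian of mass one preserves $\mathcal K$, and hence so does convolution with $M\Res$.

\begin{proof}[Proof of Theorem \ref{family}]
We first solve an approximate problem. Let $\xi:\re\to[0,1]$ be smooth and nondecreasing, with $\xi=0$ in $(-\infty,-1]$ and $\xi=1$ in $[0,\infty)$. Given $L>0$ and $a\in[0,L]$, set $\xi_1=\xi(|x_1|-a)$, $\xi_2=\xi(|x_2|-L+a)$, and
$$F_a(x,z)=(1-\xi_2)\big[(1-\xi_1)F(z)+M\xi_1\big]-M\xi_2 .$$
If $z\in\mathcal K$, then $F_a(\cdot,z)/M\in\mathcal K$. Let $\Pi$ be the projection of $\re$ onto $[0,L]$. The map
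$$(z,a)\mapsto\big(\Res*F_a(\cdot,z),\ \Pi(a+z(0)-c)\big)$$
is continuous from $\mathcal K\times[0,L]$ to itself. Its image is precompact because $\Res\in L^1$. By the Schauder--Tychonoff theorem, it has a fixed point $(z_L,a_L)$.

If $a_L=L$, then $z_L(0)\ge c$. But in this case $\xi_2\equiv1$ and $z_L\equiv-1$, a contradiction. If $a_L=0$, then $z_L(0)\le c$. In this case $F_a=M$ for $|x_2|\le L-1$, which is again a contradiction for large $L$. Thus $0<a_L<L$, and so $z_L(0)=c$, for large $L$.

The function $F_a$ is uniformly Lipschitz in $(x,z)$. By the regularity theory for $\Ds$, the $z_L$ are uniformly Lipschitz. We claim that $a_L\to\infty$. Otherwise, a subsequence of $z_L$ converges to a solution $z\in\mathcal K$ of
\begin{equation}\label{strip}
\Ds z=(1-\xi_1)f(z)+M\xi_1(1-z)\ge f(z),\qquad z(0)=c,
\end{equation}
for some finite $a$. The limit $v(x_1)=\lim_{x_2\to\infty}z$ solves the same equation. It is even, nondecreasing in $(0,\infty)$, and $v(0)\le c$. Letting $x_1\to\infty$ in the equation gives $v(+\infty)=1$. Since $2s<1$,
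$$\Ds v(t)=C_s\int_\re v'(\tau)\frac{\sgn(t-\tau)}{|t-\tau|^{2s}}\,d\tau,\qquad C_s>0 .$$
We multiply by $v'(t)$ and integrate over $t>0$. The part $\tau>0$ cancels by antisymmetry, and \eqref{strip} yields
$$0\le W(v(0))=\int_0^\infty f(v)v'\le-C_s\int_0^\infty\!\!\int_0^\infty\frac{v'(t)v'(\tau)}{(t+\tau)^{2s}}\,dt\,d\tau<0 .$$
This contradiction proves the claim. The same argument, applied to $-z_L$ with the variables exchanged, shows that $L-a_L\to\infty$. Hence a subsequence of $z_L$ converges to a solution $u\in\mathcal K$ of \eqref{eq} with $u(0)=c$. It is not constant, because $f(c)\ne0$.

Next we check the hypotheses of Lemma \ref{blow}. Condition (a) follows from the monotonicity along the coordinate half-lines. For (b), one of the derivatives of $u$ is not identically zero, say $\partial_{x_1}u$. By Lemma \ref{odd}, it is positive in the half-plane $T=\{x_1>0\}$. Let $\varphi$ be a test function supported in $T$, and let $\tilde\varphi$ be its odd extension. Formula \eqref{gs} and the positivity of $K_T$ give $Q(\tilde\varphi)\ge0$. That is,
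$$Q(\varphi)\ge-\iint\varphi(x)\varphi(y)K(x-y^*)\,dx\,dy,\qquad y^*=(-y_1,y_2).$$
Suppose that $u(x_j+\cdot)\to t_0$. Reflecting the centers and moving them slowly to the right, we may assume that $x_j\in T$ and $\operatorname{dist}(x_j,\partial T)\to\infty$. Applying the last inequality to the translates of a fixed test function, we find that $t_0$ is stable. This is false, so (b) holds.

Let $\chi$ be a blow-down. By the symmetry and the monotonicity of $u$, the set $\{\chi=1\}$ consists of two opposite sectors of some opening $\alpha\in(0,\pi)$, centered on the $x_1$-axis. Rotate it so that it becomes $\{-\alpha<\theta<0\}\cup\{\pi-\alpha<\theta<\pi\}$. The integral \eqref{H0} at $(1,0)$ is then strictly increasing in $\alpha$, and it vanishes for $\alpha=\pi/2$ by symmetry. Hence $\chi=\sgn(x_1^2-x_2^2)$. It follows that the whole family $u_R$ converges to this cone, locally uniformly away from the diagonals.

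In particular, none of $\partial_{x_1}u$, $\partial_{x_2}u$, and $\partial_\theta u$ vanishes identically. Lemma \ref{odd} gives the strict monotonicity in $|x_1|$ and $|x_2|$. The Jacobi field $\partial_\theta u=x_1\partial_{x_2}u-x_2\partial_{x_1}u$ is odd in each variable and nonpositive in the first quadrant. By the same lemma, it is negative there.

If $s>s_*$, then $\Lambda_2(s)>0$, and after a rotation $u$ satisfies case (i) of Proposition \ref{criterion} with $k=2$. So its Morse index is finite. If $s<s_*$, the index is infinite by Theorem \ref{ends}.
\end{proof}

\end{document}
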